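\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Seshadri constant of the quintic threefold]{Seshadri constants of the quintic threefold and of other Calabi--Yau complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a very general quintic threefold $X\subset\PP^4$, we prove that the Seshadri constant of the hyperplane class at a very general point $p\in X$ equals $\sqrt{5/2}$.
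This number is irrational and smaller than the volume bound, and it is computed by the section of $X$ with its tangent hyperplane at $p$.
Moreover, using cones of lines having higher contact at $p$, we obtain the values $\sqrt2$ and $\sqrt7/2$ for Calabi--Yau hypersurfaces of dimension $4$ and $5$, and we find Calabi--Yau complete intersections with irrational Seshadri constant in every dimension $n\geqslant3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a complex projective variety of dimension $n$ and let $p$ be a point of $X$.
The \emph{Seshadri constant} of the hyperplane class at $p$ is the real number
$$
\eps(X,p):=\inf\left\{\left.\frac{\deg\Gamma}{\mult_p\Gamma}\,\right|\,\Gamma\subset X\text{ is an integral curve through }p\right\}.
$$
It measures the local positivity of $\mathcal{O}_X(1)$, and at a smooth point it satisfies the \emph{volume bound} $\eps(X,p)\leqslant\sqrt[n]{\deg X}$ (see \cite[Chapter 5]{L} and \cite{Primer}).

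In this paper, we compute $\eps(X,p)$ at a very general point of a very general quintic threefold, and we do the same for several other families of complete intersections.

\smallskip
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$, and let $p\in X$ be very general.
In the Fano range the answer is known: if $d\leqslant n$ then $X$ is covered by lines and $\eps(X,p)=1$, whereas $\eps(X,p)=\frac{n+1}{n}$ for $d=n+1$ by Ito and Miura \cite{IM}.
In arbitrary degree, the estimates of Ito \cite{I1} give $\eps(X,p)\geqslant\lfloor\sqrt[n]{d}\rfloor$, which is sharp when $d$ is an $n$--th power (see also \cite{Ch} for lower bounds on threefolds).
The case of surfaces was settled only recently, after Laface and Ugaglia \cite{LU} had found the first irrational Seshadri constant at a point.
Building on OpenAI's proof of Nagata's conjecture \cite{OAI} and on its valuative form due to Tevelev \cite{T}, Rollenske \cite{R} and Cao \cite{Ca} proved that $\eps(X,p)=\sqrt d$ for $n=2$ and $d\geqslant4$.
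Thus the first case left open, both in dimension and in degree, is the quintic threefold.
We prove the following.

\begin{theorem}\label{theorem:CY}
Let $n\geqslant3$, let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $n+2$, and let $p\in X$ be a very general point.
Then
\begin{equation}\label{eq:CY}
\eps(X,p)\leqslant\sqrt{\frac{n+2}{n-1}},
\end{equation}
and equality holds if and only if $n\leqslant5$.
In particular, for the quintic threefold, the sextic fourfold and the septic fivefold, $\eps(X,p)$ equals
$$
\sqrt{\frac52},\qquad\sqrt2\qquad\text{and}\qquad\frac{\sqrt7}{2},
$$
respectively.
\end{theorem}

On a surface, a Seshadri constant either attains the volume bound or is computed by a curve.
The three numbers above do neither.
They are computed by the surface $X\cap V^{n-1}_p$, where $V^h_p$ denotes the union of the lines having contact order at least $h$ with $X$ at $p$.
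For $n\geqslant6$ a larger cone gives a better upper bound, and we do not determine $\eps(X,p)$ in that range.

\smallskip
The equalities in Theorem \ref{theorem:CY} are special cases of a statement on complete intersections.

\begin{theorem}\label{theorem:CI}
Let $(h,d)$ be one of the pairs
$$
(2,5),\quad(2,6),\quad(2,7),\quad(3,6),\quad(4,7).
$$
Let $s\geqslant0$, let $2\leqslant d_1,\dots,d_s\leqslant h$ be integers, and set $N:=d_1+\dots+d_s+h+2$.
If $X\subset\PP^N$ is a very general complete intersection of type $(d_1,\dots,d_s,d)$ and $p\in X$ is a very general point, then
$$
\eps(X,p)=\sqrt{\frac dh}.
$$
\end{theorem}

All these values are irrational, and $X$ is Calabi--Yau when $d=h+3$.
For instance, for every $n\geqslant3$ the complete intersection of a quintic and $n-3$ quadrics in $\PP^{2n-2}$ is a Calabi--Yau $n$--fold with Seshadri constant $\sqrt{5/2}$.

\smallskip
By degenerating the cone to a multiple linear space, we reduce Theorem \ref{theorem:CI} to a Nagata--type statement for surfaces in $\PP^3$ with a singular point.

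\begin{theorem}\label{theorem:surfaces}
Assume that either $(h,d)=(3,6)$, or $h\geqslant2$ is even and $h+3\leqslant d<\frac{(h+2)^2}{h}$.
Let $S\subset\PP^3$ be very general among the surfaces of degree $d$ having multiplicity $h$ at a point $p$.
Then $\eps(S,p)=\sqrt{d/h}$.
\end{theorem}

To prove it, we specialize $S$ to a cover of a cone over an elliptic curve, and we let the curve degenerate.
Several ingredients come from earlier work.
The degeneration of theta functions to monomials with exponents in an interval of prescribed real position is the main idea of \cite{OAI}.
It was applied to monomial valuations in \cite{T} and \cite[Section 4]{R}, and \cite{I2} explains the method in terms of Newton--Okounkov bodies.
The passage from a monomial valuation to an ordinary multiplicity through a ramified cover is taken from \cite{R,Ca}.
Moreover, Ottem \cite{Ot} computed nef cones of hypersurfaces in $\PP^1\times\PP^n$ by specializing to varieties ruled over a curve.

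The valuations used in \cite{T,R,Ca} are very general, whereas those arising from our surfaces are centered at a prescribed point and have prescribed jets.
We recover the missing real parameter by polarizing the elliptic curve with a $\mathbb{Q}$--divisor supported in part at a free point, and we show that the resulting cones still have covers of the required degree in $\PP^3$.

\smallskip
Section \ref{section:cones} contains the upper bounds given by the cones of lines, together with the reduction to surfaces.
In Section \ref{section:elliptic} we bound the order of contact of curves on cones over elliptic curves.
Lastly, in Section \ref{section:proofs} we construct the special surfaces, we deduce the three theorems, and we list the Seshadri constants of all very general hypersurfaces of degree at most $6$.

\subsection*{Notation}
The ground field is $\CC$.
A point of an irreducible variety is \emph{general} (resp. \emph{very general}) if it avoids a suitable proper closed subset (resp. countably many of them).
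The definition of $\eps(X,p)$ is used for any closed subscheme $X\subset\PP^N$, and a \emph{surface} in $\PP^3$ is any effective divisor.
For a divisor $D$ with rational coefficients on a smooth projective curve, $L(D)$ is the space of rational functions $f$ with $\operatorname{div}(f)+D\geqslant0$, together with $0$.
The zero function has order $+\infty$ at every point.

\section{Cones of lines and reduction to surfaces}\label{section:cones}

Let $p$ be the origin of an affine chart of $\PP^N$ with coordinates $x_1,\dots,x_N$, and let $f_j$ denote the homogeneous part of degree $j$ of a polynomial $f$.
If $f$ is the equation of a hypersurface through $p$, then its cone $V^h_p$ is defined by $f_1=\dots=f_{h-1}=0$ (cf. \cite[Section 2]{BCFS}).
Curves which are not contained in such a cone are controlled by the standard argument with hypertangent divisors (cf. \cite{P,IM}).

\begin{lemma}\label{lemma:hypertangent}
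Let $\Gamma\subset\PP^N$ be an integral curve through $p$ and let $f$ be a polynomial vanishing on $\Gamma$.
If one of $f_1,\dots,f_{h-1}$ does not vanish on $\Gamma$, then
$$
\frac{\deg\Gamma}{\mult_p\Gamma}\geqslant\frac{h}{h-1}.
$$
\end{lemma}

\begin{proof}
Let $j\leqslant h-1$ be the least index such that $f_j$ does not vanish on $\Gamma$.
On $\Gamma$ we have $f_j=-(f_{j+1}+f_{j+2}+\cdots)$, so B\'ezout's theorem gives $j\deg\Gamma\geqslant(j+1)\mult_p\Gamma$.
\end{proof}

Now we turn to curves lying on the cone.
We fix integers $1\leqslant h<d$ and $1\leqslant k\leqslant N-1$, and positive integers $e_{k+2},\dots,e_N$.
Let $\mathcal{A}$ be the vector space of tuples
$$
\mathbf{g}=(g_{k+2},\dots,g_N,F),
$$
where $g_i$ is a form of degree $e_i$ in $x_1,\dots,x_N$ and $F=F_h+\dots+F_d$.
We denote by $Z_{\mathbf g}\subset\PP^N$ the scheme defined by the forms $g_i$ and by the homogenization of $F$ in degree $d$.

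\begin{lemma}\label{lemma:section}
With the notation above, the following hold.
\begin{itemize}
\item[(i)] If $\mathbf g\in\mathcal A$ is general, then $\eps(Z_{\mathbf g},p)\leqslant\sqrt[k]{d/h}$.
\item[(ii)] Assume $k=2$. Let $S\subset\PP^3$ be any surface of degree $d$ having multiplicity $h$ at the origin $p$, and let $0<\lambda<\eps(S,p)$ be rational. Then $\eps(Z_{\mathbf g},p)\geqslant\lambda$ for general $\mathbf g\in\mathcal A$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\widetilde{\PP}$ be the blow--up of $\PP^N$ at $p$, with hyperplane class $H$ and exceptional divisor $E$.
The entries of $\mathbf g$ are arbitrary sections of the globally generated line bundles $\mathcal O(e_i(H-E))$ and $\mathcal O(dH-hE)$.
Their common zero schemes $\widetilde Z_{\mathbf g}\subset\widetilde\PP$ are the fibers of a proper family over $\mathcal A$, and $\widetilde Z_{\mathbf g}\smallsetminus E=Z_{\mathbf g}\smallsetminus\{p\}$.
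An integral curve on $\widetilde Z_{\mathbf g}$ either lies on $E$, where $H$ is trivial and $-E$ is ample, or is the strict transform of a curve on $Z_{\mathbf g}$.
Hence, for any real $\lambda\geqslant0$,
\begin{equation}\label{eq:nef}
H-\lambda E\text{ is nef on }\widetilde Z_{\mathbf g}\quad\Longleftrightarrow\quad\lambda\leqslant\eps(Z_{\mathbf g},p).
\end{equation}

If $\mathbf g$ is general, then $\widetilde Z_{\mathbf g}$ has pure dimension $k$.
Since $(H-E)^{N-k-1}$ is the class of the strict transform of a $(k+1)$--plane through $p$, we have
$$
(H-\lambda E)^k\cdot\widetilde Z_{\mathbf g}=e_{k+2}\cdots e_N\,(d-h\lambda^k).
$$
This number is non--negative when $H-\lambda E$ is nef on $\widetilde Z_{\mathbf g}$, so (i) follows from \eqref{eq:nef}.

As for (ii), let $\mathbf g_0$ be given by $g_i=x_i^{e_i}$ for $4\leqslant i\leqslant N$ and by the equation $F(x_1,x_2,x_3)$ of $S$.
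Then $Z_{\mathbf g_0}$ has the same support as $S$, and $H-\eps(S,p)E$ is nef on $\widetilde Z_{\mathbf g_0}$ by \eqref{eq:nef}.
As $H-\eta E$ is ample for small $\eta>0$, the class $H-\lambda E$ is ample on $\widetilde Z_{\mathbf g_0}$.
Ampleness is open in proper families \cite[Theorem 1.2.17]{L}, so the same holds on the general $\widetilde Z_{\mathbf g}$, and we conclude by \eqref{eq:nef}.
\end{proof}

\section{Curves on cones over elliptic curves}\label{section:elliptic}

In this section we prove the inequality on which all our lower bounds rest.
Given an integer $q\geqslant2$ and local coordinates $t,y$ at a point of a smooth surface, we consider the ideals
$$
I_K:=\left(t^iy^j\;\middle|\;i+qj\geqslant K\right),\qquad K\in\mathbb Z.
$$
We begin with an interpolation property of monomials, proved by slicing a triangle as in \cite{D,OAI}.

\begin{lemma}\label{lemma:monomials}
Let $w$ be a real number with $q-1<w<q$, and set $\delta:=w^2/q$.
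For a positive integer $m$, let $\mathcal M_m\subset\CC[\sigma,v]$ be spanned by the monomials $\sigma^kv^j$ such that
\begin{equation}\label{eq:triangle}
0\leqslant j\leqslant m\qquad\text{and}\qquad(m-j)(w-\delta)\leqslant k\leqslant(m-j)w.
\end{equation}
Set $t:=1-\sigma$, $y:=v-t^{q-1}$ and $K:=\lfloor mw\rfloor-q$.
Then $\mathcal M_m$ surjects onto $\CC[t,y]/I_K$.
\end{lemma}

\begin{proof}
We have $w-\delta=w(q-w)/q$, so that
\begin{equation}\label{eq:wdelta}
0<w-\delta<1.
\end{equation}
The polynomial $1-t^{q-1}$ is a linear combination of $\sigma,\dots,\sigma^{q-1}$, and these exponents lie in $[w-\delta,w]$.
Since $1+y=v+(1-t^{q-1})$, the binomial formula shows that
\begin{equation}\label{eq:shift}
\sigma^k(1+y)^j\in\mathcal M_m\quad\text{for any pair $(k,j)$ satisfying \eqref{eq:triangle}.}
\end{equation}

We filter $\CC[t,y]/I_K$ by the powers of $y$.
The graded pieces are the spaces $y^l\,\CC[t]/(t^{K-lq})$ with $l\geqslant0$ and $K-lq>0$.
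We fix such an $l$, and we consider an integer $k$ with
\begin{equation}\label{eq:range}
(l+1)(q-w)\leqslant k\leqslant(m-l-1)w.
\end{equation}
For this $k$, condition \eqref{eq:triangle} says that $m-j$ lies between $\frac kw$ and $\min\left\{m,\frac{k}{w-\delta}\right\}$.
By \eqref{eq:range}, we have
$$
m-\frac kw\geqslant l+1\qquad\text{and}\qquad\frac{k}{w-\delta}-\frac kw=\frac{k}{q-w}\geqslant l+1.
$$
Hence \eqref{eq:triangle} holds for $l+1$ consecutive values $j_0,\dots,j_0+l$, and \eqref{eq:shift} implies that $\mathcal M_m$ contains
$$
\sigma^k(1+y)^{j_0}y^l\equiv\sigma^ky^l\pmod{y^{l+1}}.
$$
The interval \eqref{eq:range} has length $mw-(l+1)q$, so it contains $K-lq$ consecutive integers.
The corresponding powers of $\sigma=1-t$ span $\CC[t]/(t^{K-lq})$.
Thus every graded piece is reached by elements of $\mathcal M_m$, and the lemma is proved.
\end{proof}

Let $C$ be an elliptic curve with origin $P$, let $t$ be a local parameter at $P$, and let $g$ be a rational function on $C$ with $\ord_Pg=q-1$.
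Consider a smooth connected projective curve $\Gamma'$, a morphism $\varphi\colon\Gamma'\to C$ whose image contains $P$, and a rational function $u$ on $\Gamma'$, where $\varphi$ and $u$ are not both constant.
At a point $o\in\Gamma'$ with $\varphi(o)=P$ and $u(o)=0$, we set
\begin{equation}\label{eq:nu}
\nu_o:=\min\left\{\ord_o(\varphi^*t),\ \frac1q\ord_o(u-\varphi^*g)\right\}.
\end{equation}
This is a finite positive number.
We denote by $\nu(\varphi,u)$ the sum of the $\nu_o$ over all such points.
If $\varphi$ is constant, the pull--back of a divisor whose support does not contain $P$ is understood to be zero.

\begin{proposition}\label{proposition:cone}
Let $a\geqslant0$ be an integer, set $q:=2a+2$, and let $\kappa$ be a rational number with $\frac1q<\kappa<2$.
For any real number $0<\lambda<\sqrt{q(2a+\kappa)}$, there exist an elliptic curve $C$ with origin $P$, a point $O\in C$ of order two, and a point $Q\in C$ with $2Q\not\sim2P$, having the following property.
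Set
$$
D:=2aO+\kappa Q.
$$
If $g$, $\varphi$, $u$ are as above, and $A$ is a divisor on $\Gamma'$ such that $A\geqslant\varphi^*D$ and $u\in L(A)$, then
$$
\deg A\geqslant\lambda\,\nu(\varphi,u).
$$
\end{proposition}

\begin{proof}
We set $\delta:=2a+\kappa$ and $w:=\sqrt{q\delta}$.
The assumption on $\kappa$ is equivalent to $q-1<w<q$.
Together with \eqref{eq:wdelta}, this shows that
$$
\eta:=\frac{w-2a-1}{\kappa}\quad\text{satisfies}\quad0<\eta<1.
$$
For a real number $0<\tau<1$, we take the curve $C:=\CC^*/\tau^{\mathbb Z}$ with coordinate $z$, and the points
$$
P:=[1],\qquad O:=\big[\tau^{-1/2}\big],\qquad Q:=\big[\sqrt{-1}\,\tau^{-\eta}\big].
$$
Then $O$ has order two, and $2Q\not\sim2P$ because $-\tau^{-2\eta}\notin\tau^{\mathbb Z}$.
We shall see that any sufficiently small $\tau$ works.

\begin{claim}\label{claim:theta}
Fix real numbers $\gamma_1,\dots,\gamma_\ell\in(0,1)$ with sum $\gamma$, and for each $\tau$ let $z_1,\dots,z_\ell\in\CC^*$ satisfy $|z_i|=\tau^{-\gamma_i}$.
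For any integer $k$ with $-\gamma<k<\ell-\gamma$, there exist functions $f_\tau\in L([z_1]+\dots+[z_\ell])$ which converge to $z^k$ as $\tau\to0$, uniformly on compact subsets of $\CC^*$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:theta}]
The function
$$
\theta(z):=\prod_{i\geqslant0}(1-\tau^iz)\prod_{i\geqslant1}(1-\tau^iz^{-1})
$$
is holomorphic on $\CC^*$, its zeros are simple and are the points of $\tau^{\mathbb Z}$, and $\theta(\tau z)=-z^{-1}\theta(z)$.
We choose $z_0$ with $z_0^\ell=\tau^{-k}z_1\cdots z_\ell$, and we define
$$
f_\tau(z):=z^k\,\frac{\theta(z/z_0)^\ell}{\theta(z/z_1)\cdots\theta(z/z_\ell)}.
$$
The choice of $z_0$ gives $f_\tau(\tau z)=f_\tau(z)$, so $f_\tau\in L([z_1]+\dots+[z_\ell])$.
Moreover, $|z_0|=\tau^{-\gamma_0}$ with $\gamma_0=(\gamma+k)/\ell\in(0,1)$.
Thus, for $0\leqslant i\leqslant\ell$, both $z/z_i$ and $\tau z_i/z$ tend to zero uniformly on compact subsets of $\CC^*$, and $\theta(z/z_i)$ tends to $1$.
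\end{proof}

Let us introduce the positive numbers
$$
\alpha:=a+\kappa\eta=w-a-1\qquad\text{and}\qquad\beta:=a+\kappa(1-\eta)=a+1-(w-\delta),
$$
and let us fix an integer $c$ such that $c\alpha\geqslant1$ and $c\beta\geqslant1$.
When Claim \ref{claim:theta} is applied to the divisor $\lfloor iD\rfloor=2ai\,O+\lfloor i\kappa\rfloor Q$ with $i\geqslant c$, we have
$$
\gamma=ai+\lfloor i\kappa\rfloor\eta>i\alpha-1\geqslant(i-c)\alpha
\quad\text{and}\quad
\ell-\gamma=ai+\lfloor i\kappa\rfloor(1-\eta)>i\beta-1\geqslant(i-c)\beta.
$$
So $z^k$ is a limit of elements of $L(iD)$ whenever $-(i-c)\alpha\leqslant k\leqslant(i-c)\beta$.

Let $\xi$ be the coordinate on $\mathbb A^1$.
For a positive integer $m$, we consider the space
$$
\mathcal W_m:=\bigoplus_{j=0}^{m}L\big((m+c-j)D\big)\,\xi^j
$$
of rational functions on $C\times\mathbb A^1$.
For all small $\tau$, we regard its elements as holomorphic functions of $(z,\xi)$ on a fixed neighborhood of $(1,0)$, and we denote by $\mathcal O$ the ring of holomorphic germs at this point.
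We have just seen that, as $\tau\to0$, each monomial
$$
z^k\xi^j\qquad\text{with}\qquad0\leqslant j\leqslant m,\quad-(m-j)\alpha\leqslant k\leqslant(m-j)\beta
$$
is a limit of elements of $\mathcal W_m$.
In the coordinates $\sigma:=z^{-1}$ and $v:=\sigma^{a+1}\xi$, we have
$$
z^k\xi^j=\sigma^{-(a+1)m}\cdot\sigma^{(a+1)(m-j)-k}\,v^j.
$$
Since $a+1-\beta=w-\delta$ and $a+1+\alpha=w$, these monomials span the product of $\mathcal M_m$ by the unit $\sigma^{-(a+1)m}$.
As in Lemma \ref{lemma:monomials}, we put $t=1-\sigma$, $y=v-t^{q-1}$ and $K=\lfloor mw\rfloor-q$.
Spanning the finite dimensional space $\mathcal O/I_K$ is an open condition, so the lemma shows that $\mathcal W_m$ surjects onto $\mathcal O/I_K$ if $\tau$ is small enough with respect to $m$.

Let $M$ be the largest multiple of $q$ which is smaller than $K$.
The ratio $M/(m+c)$ tends to $w$ as $m$ grows.
So we may fix first $m$ and then $\tau$ in such a way that $M\geqslant\lambda(m+c)$ and there exist $G_1,G_2\in\mathcal W_m$ with
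\begin{equation}\label{eq:G}
G_1\equiv t^M\qquad\text{and}\qquad G_2\equiv y^{M/q}\pmod{I_{M+1}}.
\end{equation}

Now let $g$, $\varphi$, $u$ and $A$ be as in the statement.
We have $y=\sigma^{a+1}(\xi-g_0)$, where $g_0:=z^{a+1}t^{q-1}$.
Multiplying $g$ and $u$ by the same non--zero constant, we may assume that $g\equiv g_0$ modulo $t^q$.
Then \eqref{eq:nu} is unchanged when $g$ is replaced by $g_0$, that is
$$
\nu_o=\min\left\{\ord_o(\psi^*t),\ \tfrac1q\ord_o(\psi^*y)\right\},\qquad\text{where }\psi:=(\varphi,u)\colon\Gamma'\dashrightarrow C\times\mathbb A^1.
$$
In particular, the pull--back of an element of $I_M$ (resp. $I_{M+1}$) has order at least $M\nu_o$ (resp. $(M+1)\nu_o$) at $o$.

We may assume that at least one point $o$ contributes to $\nu(\varphi,u)$.
By \eqref{eq:G}, one of the functions $\psi^*G_1$, $\psi^*G_2$ has order exactly $M\nu_o$ there, so it is not identically zero.
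This function vanishes to order at least $M\nu_{o'}$ at every contributing point $o'$.
On the other hand, it belongs to $L((m+c)A)$, because $\varphi^*D\leqslant A$ and $u\in L(A)$.
Comparing zeros and poles, we obtain $M\,\nu(\varphi,u)\leqslant(m+c)\deg A$, which gives the required inequality.
\end{proof}

\section{Seshadri constants of singular surfaces and of complete intersections}\label{section:proofs}

We now construct surfaces in $\PP^3$ to which Proposition \ref{proposition:cone} applies.

\begin{proposition}\label{proposition:special}
Let $(h,d)$ be as in Theorem \ref{theorem:surfaces}.
For any real number $0<\rho<\sqrt{d/h}$, there exists a surface $S\subset\PP^3$ of degree $d$, having multiplicity $h$ at the origin $p$, such that $\eps(S,p)\geqslant\rho$.
\end{proposition}

\begin{proof}
Given an integral curve $\Gamma\subset\PP^3$ through $p$, we denote by $\Gamma'$ its normalization and by $B$ the pull--back to $\Gamma'$ of the plane at infinity.
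Then $\deg B=\deg\Gamma$, and a polynomial of degree $k$ in $x_1,x_2,x_3$ restricts to an element of $L(kB)$.
For a point $o\in\Gamma'$ lying over $p$ we set $\mu_o:=\min_i\ord_ox_i$, so that $\sum_o\mu_o=\mult_p\Gamma$.

\smallskip
\noindent\textbf{Case $h$ even.}
We set
$$
a:=\frac h2,\qquad b:=a+1,\qquad r:=d-2b,\qquad\kappa:=\frac{ar}{b}.
$$
The assumption on $d$ means that $r\geqslant1$ and $\kappa<2$.
Moreover, $q=2b$, $\kappa>\frac1q$ and $q(2a+\kappa)=hd$.
Let $C,P,O,Q$ be given by Proposition \ref{proposition:cone} for $\lambda:=h\rho$.

Let $x$ be a function on $C$ with divisor $2P-2O$.
Then $\CC(x)$ is the fixed field of the inversion $\iota$ of $C$, and the function $x-x(Q)$ has simple zeros at the distinct points $Q$ and $\iota(Q)$.
The divisor $2bO+rQ-(2b-1)P$ has degree $r+1\geqslant2$, so its linear system has no base points.
Hence there exists
$$
g\in L(2bO+rQ)\qquad\text{with}\qquad\ord_Pg=2b-1\quad\text{and}\quad\ord_Qg=-r.
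$$
Since $\ord_Pg$ is odd, we have $g\notin\CC(x)$, and $x$ and $g$ generate the function field of $C$.
Let us write
$$
\Phi(x,T):=\big(x-x(Q)\big)^r\,(T-g)(T-\iota^*g)=\Phi_2(x)T^2+\Phi_1(x)T+\Phi_0(x).
$$
The coefficients are invariant under $\iota$ and have no poles outside $O$, so they are polynomials in $x$.
Looking at their orders at $P$ and $O$, we see that
\begin{itemize}
\item $\Phi_2$ has degree $r$, and $\Phi_2(0)\neq0$;
\item $\Phi_1$ has degree at most $b+r$, and it is divisible by $x^b$;
\item $\Phi_0$ has degree at most $2b+r=d$, and it is divisible by $x^{2b-1}=x^{h+1}$.
\end{itemize}
We define $S$ by the polynomial
$$
F:=\Phi\big(x_1,\ x_2^a+x_3^b\big).
$$
Its part of lowest degree is $\Phi_2(0)x_2^h$.
Its terms have degree at most $d$, and $x_1^rx_3^{2b}$ is one of them.
Thus $S$ has degree $d$ and multiplicity $h$ at $p$.

Let $\Gamma\subset S$ be an integral curve through $p$.
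There exists a morphism $\varphi\colon\Gamma'\to C$ such that
$$
\varphi^*x=x_1\qquad\text{and}\qquad\varphi^*g=x_2^a+x_3^b.
$$
Indeed, if $x_1$ is not constant on $\Gamma$, these formulas define an inclusion of function fields, because $\Phi/\Phi_2$ is the minimal polynomial of $g$ over $\CC(x)$.
Otherwise $x_1$ vanishes on $\Gamma$, hence so does $x_2^a+x_3^b$, and we take the constant map with value $P$.

We put $u:=x_2^a$ and $A:=aB$, so that $u\in L(A)$.
If $\varphi$ and $u$ were both constant, so would be $x_1,x_2,x_3$, which is absurd.
The poles of $x$ and $g$ give $\varphi^*(2O)\leqslant B$ and $\varphi^*(rQ)\leqslant bB$.
As these two pull--backs have disjoint supports, we obtain
$$
\varphi^*D=a\,\varphi^*(2O)+\frac ab\,\varphi^*(rQ)\leqslant aB=A.
$$
Finally, let $o\in\Gamma'$ be a point over $p$.
Then $\varphi(o)=P$ and $u(o)=0$.
Since $x$ has a double zero at $P$ and $u-\varphi^*g=-x_3^b$, we have
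$$
\nu_o=\tfrac12\min\{\ord_ox_1,\ \ord_ox_3\}\geqslant\tfrac12\,\mu_o.
$$
Proposition \ref{proposition:cone} now yields $a\deg\Gamma\geqslant\frac\lambda2\mult_p\Gamma$, that is $\deg\Gamma\geqslant\rho\mult_p\Gamma$.

\smallskip
\noindent\textbf{Case $(h,d)=(3,6)$.}
Here $S$ is a triple cover of a degenerate form of the double planes used in \cite[Section 5]{R}.
Let $C,P,Q$ be given by Proposition \ref{proposition:cone} for $a=0$, $q=2$, $\kappa=1$ and $\lambda=\rho$, so that $D=Q$.
We choose non--zero functions $g\in L(2Q-P)$ and $g'\in L(3Q-2P)$.
Since $2Q\not\sim2P$, they have poles of order exactly $2$ and $3$ at $Q$, and $\ord_Pg=1$.
Thus $(g,g')$ identifies $C$ with a smooth Weierstrass cubic, and $P$ with the point $(0,0)$.
As $\ord_Pg'\geqslant2$, the equation of this cubic has the form
$$
\Psi(T,W):=W^2+c_1TW+c_3W-c_0T^3-c_2T^2,
$$
where $c_3\neq0$ by smoothness.
We define $S$ by the polynomial
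$$
F:=\Psi\left(x_1+x_2^2,\ \frac{c_2}{c_3}\,x_1^2+x_3^3\right).
$$
The quadratic terms cancel, the remaining terms have degree between $3$ and $6$, and both $x_3^3$ and $x_3^6$ occur.
So $S$ is a sextic with a triple point at $p$.

Given an integral curve $\Gamma\subset S$ through $p$, the two arguments of $\Psi$ define a morphism $\varphi\colon\Gamma'\to C$ with $\varphi^*g=x_1+x_2^2$.
We put $u:=x_1$ and $A:=B$.
Again $\varphi$ and $u$ are not both constant, and $\varphi^*Q\leqslant A$ because $\varphi^*g\in L(2B)$.
At a point $o$ over $p$, we have $\varphi(o)=P$, $u(o)=0$ and
$$
\nu_o=\min\left\{\ord_o(x_1+x_2^2),\ \ord_ox_2\right\}\geqslant\mu_o.
$$
Hence $\deg\Gamma\geqslant\rho\mult_p\Gamma$ by Proposition \ref{proposition:cone}.
\end{proof}

We combine Proposition \ref{proposition:special} with Lemma \ref{lemma:section}, applied to all positive rational numbers $\lambda<\sqrt{d/h}$.
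For $(h,d)$ as in Theorem \ref{theorem:surfaces}, $k=2$, and any choice of $N$ and of the degrees $e_i$, this gives
\begin{equation}\label{eq:Z}
\eps(Z_{\mathbf g},p)=\sqrt{d/h}\qquad\text{for very general }\mathbf g\in\mathcal A.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theorem:surfaces}]
This is the case $N=3$ of \eqref{eq:Z}.
\end{proof}

In the next two proofs, we use that the pairs $(X,p)$ form an irreducible family and that projectivities act transitively on $\PP^N$.
It is therefore enough to take $p$ to be the origin, and the homogeneous parts of positive degree of the equations of $X$ to be very general forms.

\begin{proof}[Proof of Theorem \ref{theorem:CI}]
Each of the five pairs $(h,d)$ satisfies the assumption of Theorem \ref{theorem:surfaces}, as well as the inequality
\begin{equation}\label{eq:threshold}
\sqrt{\frac dh}<\frac{h}{h-1}.
\end{equation}
Let $f^{(1)},\dots,f^{(s)},f$ be the equations of $X$, of degrees $d_1,\dots,d_s,d$.
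We consider the cone $V$ defined by the forms
\begin{equation}\label{eq:forms}
f_1,\dots,f_{h-1}\qquad\text{and}\qquad f^{(i)}_1,\dots,f^{(i)}_{d_i}\quad\text{for }1\leqslant i\leqslant s.
\end{equation}
There are $h-1+d_1+\dots+d_s=N-3$ of them.
Together with $F:=f_h+\dots+f_d$, they form a very general tuple $\mathbf g$ as in Section \ref{section:cones} with $k=2$, and $X\cap V=Z_{\mathbf g}$.
Hence \eqref{eq:Z} gives
$$
\eps(X,p)\leqslant\eps(X\cap V,p)=\sqrt{d/h}.
$$

It remains to consider an integral curve $\Gamma\subset X$ through $p$ which is not contained in $V$.
On $\Gamma$ we have $f^{(i)}_{d_i}=-\big(f^{(i)}_1+\dots+f^{(i)}_{d_i-1}\big)$, with $d_i\leqslant h$.
So one of the forms \eqref{eq:forms} of degree at most $h-1$ does not vanish on $\Gamma$.
By Lemma \ref{lemma:hypertangent} and \eqref{eq:threshold}, we have $\deg\Gamma>\sqrt{d/h}\,\mult_p\Gamma$.
Therefore $\eps(X,p)=\eps(X\cap V,p)$.
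\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:CY}]
For $3\leqslant n\leqslant5$, equality in \eqref{eq:CY} is the case $s=0$ and $(h,d)=(n-1,n+2)$ of Theorem \ref{theorem:CI}.
For $n\geqslant6$, we apply Lemma \ref{lemma:section}(i) to $X\cap V^{n-2}_p$, with $N=n+1$, $k=3$ and $(h,d)=(n-2,n+2)$.
We obtain
$$
\eps(X,p)\leqslant\sqrt[3]{\frac{n+2}{n-2}}<\sqrt{\frac{n+2}{n-1}},
$$
where the last inequality holds because $(n+2)(n-2)^2-(n-1)^3=n^2-7n+9$ is positive.
\end{proof}

\begin{remark}\label{remark:nef}
Let $X$ and $p$ be as in Theorem \ref{theorem:CI}.
By the Lefschetz theorem the blow--up of $X$ at $p$ has Picard number two, so its nef cone is spanned by $H$ and $H-\sqrt{d/h}\,E$.
The second ray is irrational.
It is also big, because \eqref{eq:threshold} gives $(d/h)^{(e-1)/2}<e$ for $2\leqslant e\leqslant h$, and hence $(d/h)^{(\dim X)/2}<d_1\cdots d_s\,d=\deg X$.
\end{remark}

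We close with the hypersurfaces of small degree, for which the picture is now complete.

\begin{example}\label{example:small d}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of dimension $n\geqslant2$ and degree $d\leqslant6$, and let $p\in X$ be very general.\\
\textbf{Case $d\leqslant n$.} There is a line of $X$ through $p$, so $\eps(X,p)=1$.\\
\textbf{Case $d=n+1$.} We have $\eps(X,p)=\frac{n+1}{n}$ by \cite{IM}.\\
\textbf{Case $d\geqslant n+2$.} Using \cite{R,Ca} for surfaces and Theorem \ref{theorem:CI} in higher dimension, we find
$$
\eps(X,p)=\left\{\begin{array}{ll}
\sqrt d&\text{if }n=2\text{ and }d=4,5,6,\\[2pt]
\sqrt{d/2}&\text{if }n=3\text{ and }d=5,6,\\[2pt]
\sqrt2&\text{if }n=4\text{ and }d=6.
\end{array}\right.
$$
\end{example}

\end{document}
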